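\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Determining a solution of the semilinear heat equation from its blow-up profile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\leftline{\small\qquad\qquad{\bf AMS classification:} 35K58, 35B44, 35B60, 35R25, 35R30.}

\begin{abstract}
We ask whether a solution of $u_t=\Delta u+|u|^{p-1}u$, on $\R^n$ or on a bounded domain,
is determined by the profile that it leaves at its blow-up time $T$.
For Sobolev subcritical $p$ we show that it is.
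The final profiles of two different solutions have contact of finite order at every point,
blow-up points included, and they can coincide only on a set of Hausdorff dimension at most $n-1$.
No symmetry, sign or nondegeneracy condition is needed, and the blow-up points need not be isolated.
For arbitrary $p>1$ we obtain the same conclusions at regular points, provided
$\|u(t)\|_\infty^{p-1}=o((T-t)^{-3/2})$; this includes all blow-up of type~I.
The main tool is a localised frequency function, which we bound in spite of a large critical potential.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Recovering an earlier temperature from a later one is among the oldest ill-posed problems.
Although continuous dependence fails, uniqueness holds, and by the early 1970s it was known
to survive the addition of bounded lower order terms, \cite{LM,AN,BT}.
Applied to the difference of two solutions, this settles the matter for a semilinear equation
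for as long as the solutions stay bounded.

It was recognised in the same period that they need not stay bounded, \cite{Fujita}.
The standard model is
\begin{equation}\label{eqn:pde}
u_t=\Delta u+F(u)\ \mbox{ in }\Omega\times(0,T),\qquad
u=0\ \mbox{ on }\partial\Omega\times(0,T),\qquad F(u)=|u|^{p-1}u,
\end{equation}
with $p>1$; see \cite{QS} for its history.
In the subcritical range $(n-2)p<n+2$ the forward picture is now very detailed, thanks above all to
Giga and Kohn \cite{GK85,GK89}, Filippas and Kohn \cite{FK}, Herrero and Vel\'azquez \cite{HV,V92,V93},
and Merle and Zaag \cite{MZ}.
Blow-up is of type~I, which means that $(T-t)|u|^{p-1}$ is bounded, and the solution leaves a
{\it final profile\/}
\[
u^*(x)=\lim_{t\to T}u(x,t)\in[-\infty,\infty].
\]
Our subject is the inverse question: does $u^*$ determine $u$, and how much of $u^*$ is needed?

The classical argument breaks down here. The difference of two solutions satisfies a heat equation
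with a potential of size $1/(T-t)$, and a potential of this size can bring every solution to rest at time $T$.
Nor is it enough to work away from the blow-up set. On a bounded domain a source acting on an arbitrarily
small ball can steer the temperature exactly to zero, \cite{LR}, and one has to show that a singularity
cannot act as such a source.

Some cases are covered by existing methods. If $\Omega=\R^n$, the solutions are bounded outside a ball
and their profiles agree on the whole exterior of that ball, then the theorem of Escauriaza, Seregin and
\v Sver\'ak \cite{ESS} applies. By the controllability just mentioned, that theorem has no counterpart on
bounded domains. In one dimension, or for radial solutions, one can count intersections, \cite{Angenent}.
At a blow-up point, the classification in \cite{HV,V92} shows that a solution has contact of finite order
with one particular solution, the spatially constant one.
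The closest work on two general solutions is that of Fermanian Kammerer and Zaag \cite{FZ} and of
Nguyen and Zaag \cite{NZ}, who expand the difference at a nondegenerate blow-up point.
Such expansions leave open whether two different solutions can agree to all orders.
Linear strong unique continuation, \cite{Poon,Chen,EFV}, does not decide this either, since potentials of
critical size are admitted there only when they are small, \cite{EV}.

The analogous question for mean curvature flow has recently been answered for asymptotically conical
singularities by Daniels-Holgate and Hershkovits \cite{DH}; see also the conditional result for
nondegenerate neck pinches in \cite{DHS}. The subcritical singularities of \eqref{eqn:pde} are not conical.
They correspond to the cylindrical ones, and may be degenerate or lie on a continuum.

\medskip
We divide the question into three parts, each of which occupies one section and ends with a theorem.
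Problem~1 in Section~\ref{sec:P1} is global: we show that the difference of two solutions cannot fade like
$e^{-c/(T-t)}$ on any ball.
Problem~2 in Section~\ref{sec:P2} is uniqueness from the profile near a regular point, for any $p>1$.
Problem~3 in Section~\ref{sec:P3} is uniqueness from the profile near a blow-up point.
The outcome, Theorem~\ref{thm:main}, is a complete answer in the subcritical range:
the solution is determined by $u^*$ on any set of dimension greater than $n-1$, and also by
$u^*$ up to an error that is flat at a single point.
A technical lemma is proved in the appendix.
Faster blow-up than that allowed in Problem~1, and blow-up points for critical or supercritical $p$,
are not covered.

\section{Problem 1}\label{sec:P1}

Throughout, $n\ge1$, $p>1$, and $\Omega$ is either $\R^n$ or a bounded connected open set with smooth
boundary and outer normal $\nu$. A solution is a real classical solution of \eqref{eqn:pde} that is bounded
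on $\Omega\times(0,T')$ for every $T'<T$. We use the three time variables
\[
t,\qquad \tau=T-t,\qquad s=-\log\tau
\]
interchangeably. Constants may depend on the solutions under consideration.

\begin{problem}\label{P1}
Given two different solutions $u$, $v$ with
\begin{equation}\label{eqn:rate}
\|u(t)\|_\infty^{p-1}+\|v(t)\|_\infty^{p-1}=o(\tau^{-3/2})\quad\mbox{as }t\to T,
\end{equation}
find a lower bound for $w=u-v$ on an arbitrary ball in $\Omega$.
\end{problem}

The difference satisfies
\begin{equation}\label{eqn:w}
w_t=\Delta w+Vw,\qquad V=\Phi(u,v),\qquad
\Phi(a,b)=\int_0^1F'(b+\theta(a-b))\,d\theta\ \ge0,
\end{equation}
so that $\|V(t)\|_\infty=o(\tau^{-3/2})$. By parabolic regularity, $w$ and $\nabla w$ are bounded by a power
of $1/\tau$ as $t\to T$. Moreover $w_t$, $\nabla w_t$ and $\nabla^2w$ are continuous and bounded on compact
time intervals in $(0,T)$, which justifies the differentiations below.

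\subsection{The frequency function}

Let
\[
\rho(y)=(4\pi)^{-n/2}e^{-|y|^2/4},\qquad L=\Delta-\tfrac12y\cdot\nabla,
\]
and let $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $L^2(\rho\,dy)$.
On $\R^n$ the operator $-L$ is selfadjoint with spectrum $\frac12\N_0$, and the eigenfunctions for $m/2$ are
the Hermite polynomials of degree $m$. Integration by parts gives
$\|\,|y|g\|^2\le4n\|g\|^2+16\|\nabla g\|^2$, and hence
\begin{equation}\label{eqn:tail}
\int_{|y|>K}g^2\rho\,dy\le\frac{C(1+N)}{K^2}\,\|g\|^2,\qquad\mbox{where }N=\frac{\|\nabla g\|^2}{\|g\|^2}.
\end{equation}

We call a point $x\in\Omega$ and a function $\chi\in C_c^\infty(\R^n;[0,1])$ {\it admissible with radius $d$\/} if
\[
\chi=1\mbox{ on }B_d(x),\qquad(\xi-x)\cdot\nu(\xi)\ge0\ \mbox{ for }\xi\in\partial\Omega\cap\supp\chi .
\]
For such a pair we set, on $\Omega_s=e^{s/2}(\Omega-x)$,
\[
g_x(y,s)=(\chi w)(x+\sqrt\tau\,y,t),\qquad U_x(y,s)=\tau V(x+\sqrt\tau\,y,t),
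\]
and take all integrals over $\Omega_s$. Then
\begin{equation}\label{eqn:g}
\partial_sg_x=Lg_x+U_xg_x+f_x,
\end{equation}
where $f_x$ is the rescaled version of $-\tau(2\nabla\chi\cdot\nabla w+w\Delta\chi)$.
This source vanishes for $|y|<de^{s/2}$ and is bounded by a power of $e^s$. Therefore
\begin{equation}\label{eqn:source}
\|f_x(s)\|\le\exp(-d^2e^s/10)
\end{equation}
for large $s$, uniformly in $x$ when $\chi$ and $d$ are fixed. Where $g_x(s)\ne0$ we put
\[
N_x(s)=\frac{\|\nabla g_x(s)\|^2}{\|g_x(s)\|^2},\qquad\eps_x(s)=\frac{\|f_x(s)\|}{\|g_x(s)\|}.
\]
The quotient $N_x$ is Poon's frequency \cite{Poon}. Cut-offs were introduced into it in \cite{EFV}, and the
sign of the boundary term below is used as in \cite{Poon,PW}. We drop the index $x$ when it is fixed.

\begin{lemma}\label{lem:freq}
Whenever $g(s)\neq0$, and for any $c\in\R$,
\begin{align}
&\Bigl|\frac{d}{ds}\log\|g\|+N-\frac{\langle Ug,g\rangle}{\|g\|^2}\Bigr|\le\eps,\label{eqn:mass}\\
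&N'\le-\frac{\|Lg+Ng\|^2}{\|g\|^2}+2\,\frac{\|(U-c)g\|^2}{\|g\|^2}+2\eps^2.\label{eqn:freq}
\end{align}
\end{lemma}

\begin{proof}
Since $g=0$ on $\partial\Omega_s$, we have $\frac{d}{ds}\|g\|^2=2\langle g,g_s\rangle$, which gives \eqref{eqn:mass}.
The boundary moves with normal velocity $\frac12y\cdot\nu$, so on it
$g_s=-\frac12(y\cdot\nu)\partial_\nu g$. Consequently
\[
\frac{d}{ds}\|\nabla g\|^2=-2\langle Lg,g_s\rangle
-\frac12\int_{\partial\Omega_s}(y\cdot\nu)(\partial_\nu g)^2\rho\ \le\ -2\langle Lg,g_s\rangle .
\]
The function $X=Lg+Ng$ is orthogonal to $g$. Hence
\[
\|g\|^2N'\le-2\langle X,g_s\rangle=-2\|X\|^2-2\langle X,(U-c)g+f\rangle
\le-\|X\|^2+\|(U-c)g+f\|^2. \qedhere
\]
\end{proof}

\subsection{The lower bound}

These inequalities are useful only while $g$ is larger than the source. The next lemma shows that if this
happens along a sequence of times, then it happens from some time on, and by a wide margin.

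\begin{lemma}\label{lem:dichotomy}
Assume \eqref{eqn:rate}, let $(x,\chi)$ be admissible with radius $d$, and put $Q(s)=-e^{-s}\log\|g(s)\|$.
If $\liminf_{s\to\infty}Q(s)<d^2/10$, then $Q(s)\to0$.
\end{lemma}

\begin{proof}
Write $b=d^2/10$, $\varphi=-\log\|g\|$, and choose $a\in(0,b)$ with $\liminf Q<a$.
We have $\|U\|_\infty=o(e^{s/2})$, and $\eps\le1$ at large times at which $Q\le b$.
By Lemma~\ref{lem:freq} there is a decreasing function $\eta(s)\to0$ such that, at these times,
\begin{equation}\label{eqn:crude}
N'\le\eta e^s,\qquad|\varphi'-N|\le\eta e^s .
\end{equation}
Suppose that $Q\ge b$ at arbitrarily large times. Then there are arbitrarily large $\sigma$ with
$Q(\sigma)=a$ and $Q'(\sigma)\le0$, that is, $\varphi'(\sigma)\le\varphi(\sigma)=ae^\sigma$.
For $s\ge\sigma$, and for as long as $Q\le b$, \eqref{eqn:crude} gives in turn
\[
N(s)\le(a+2\eta(\sigma))e^s,\qquad\varphi'(s)\le(a+3\eta(\sigma))e^s,\qquad Q(s)\le a+3\eta(\sigma).
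\]
For large $\sigma$ the last bound is less than $b$, so $Q$ never returns to $b$. This is a contradiction.

Thus \eqref{eqn:crude} holds for all large $s$, and two integrations give $\limsup Q\le0$.
The inequality $\liminf Q\ge0$ follows from the upper bound on $w$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $u\not\equiv v$ satisfy \eqref{eqn:rate}. Then $\log\|g_x(s)\|=o(e^s)$ for every admissible pair $(x,\chi)$.
In particular $\eps_x(s)\le e^{-s}$ for large $s$.
\end{theorem}

\begin{proof}
Consider the closed set
\[
S=\Bigl\{x\in\overline\Omega:\ \limsup_{t\to T}\,\tau\log\|w(t)\|_{L^2(\Omega\cap B_r(x))}\ge0\ \mbox{ for all }r>0\Bigr\}.
\]
We make two observations.
\begin{itemize}
\item[(a)] If $x_1\in S$, $(x,\chi)$ is admissible with radius $d$ and $|x-x_1|\le d/4$, then
$\log\|g_x\|=o(e^s)$. Indeed, integrating only over $B_{d/4}(x_1)\subset B_{d/2}(x)$ shows that
$\liminf Q\le d^2/32$, and Lemma~\ref{lem:dichotomy} applies.
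\item[(b)] If $\log\|g_x\|=o(e^s)$, then $x\in S$. Indeed, for large $s$ the exterior of $B_r(x)$ contributes
at most $\exp(-r^2e^s/10)$ to $\|g_x\|$.
\end{itemize}
By (a) it suffices to prove $\Omega\subset S$. Choose $t_0\in(0,T)$ with $w(t_0)\ne0$.

If $\Omega=\R^n$, Lemma~\ref{lem:freq} also holds with $\chi\equiv1$ and $\eps=0$.
It shows that $N_x$ and $\log\|g_x\|$ stay finite after the time $t_0$ and that both are $o(e^s)$.
So every $x$ belongs to $S$, as in (b).

If $\Omega$ is bounded, the same computation without the weight gives the classical inequalities
of \cite{AN,BT} for $\Lambda=\|\nabla w\|^2_{L^2(\Omega)}/\|w\|^2_{L^2(\Omega)}$, namely
\[
\frac{d\Lambda}{dt}\le\|V\|_\infty^2=o(\tau^{-3}),\qquad\frac{d}{dt}\log\|w\|_{L^2(\Omega)}\ge-\Lambda .
\]
Hence $\tau\log\|w\|_{L^2(\Omega)}\to0$, and by compactness of $\overline\Omega$ there is a point $x_1\in S$.
If $x_1\in\partial\Omega$, let $x=x_1-\frac d4\nu(x_1)$ with $d$ small. On $\partial\Omega\cap B_{2d}(x)$ we have
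$(\xi-x)\cdot\nu(\xi)=\frac d4+O(d^2)>0$. So $x$ has an admissible cut-off with radius $d$, and $x\in S$ by
(a) and (b). Thus $S\cap\Omega$ is not empty. By (a) and (b), with cut-offs supported in $\Omega$, it is open.
It is also closed in the connected set $\Omega$, so it equals $\Omega$.
\end{proof}

\section{Problem 2}\label{sec:P2}

A point $x_0\in\Omega$ is {\it regular\/} for $u$ if $u$ is bounded on $B_r(x_0)\times(0,T)$ for some $r>0$,
and is a {\it blow-up point\/} otherwise. Near a regular point $u$ extends continuously to $t=T$,
so that $u^*$ is defined and finite there.

\begin{problem}\label{P2}
Given $u^*$ near one regular point $x_0$, up to an error that vanishes to infinite order at $x_0$,
determine $u$ in $\Omega\times(0,T)$.
\end{problem}

Let $u\not\equiv v$ satisfy \eqref{eqn:rate}. Fix a ball $B=B_{2d}(x_0)\Subset\Omega$ and a cut-off
$\chi\in C_c^\infty(B;[0,1])$ with $\chi=1$ on $B_d(x_0)$. We use this $\chi$ for all centres $x\in B_{d/2}(x_0)$.
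So that the argument can be used again in Section~\ref{sec:P3}, we do not yet assume $x_0$ to be regular.
We assume only that $\tau V$ is bounded on $B\times(0,T)$, that for each $K$
\begin{equation}\label{eqn:H1}
\sup\bigl\{\tau|V(\xi,t)-V(\xi',t)|:\ \xi,\xi'\in B,\ |\xi-\xi'|\le K\sqrt\tau\bigr\}\to0\quad\mbox{as }t\to T,
\end{equation}
and that
\begin{equation}\label{eqn:H2}
\liminf_{s\to\infty}N_{x_0}(s)<\infty .
\end{equation}
These are the hypotheses of Lemmas~\ref{lem:trap}--\ref{lem:final}.

\subsection{Trapping the frequency}

Since $g_x$ is now a compactly supported function on $\R^n$, the spectral theorem gives
\begin{equation}\label{eqn:gap}
\|Lg_x+N_xg_x\|\ge\dist(N_x,\tfrac12\N_0)\,\|g_x\|.
\end{equation}
By \eqref{eqn:tail} and \eqref{eqn:H1}, for each fixed $\mu$,
\begin{equation}\label{eqn:osc}
\|(U_x-U_x(0,s))g_x\|\le o(1)\|g_x\|\qquad\mbox{whenever }N_x(s)\le\mu,
\end{equation}
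where $o(1)\to0$ as $s\to\infty$ uniformly in $x\in B_{d/2}(x_0)$.
Put $b=d^2/80$, so that $\|f_x\|\le\exp(-2be^s)$ for large $s$ by \eqref{eqn:source}.

\begin{lemma}\label{lem:trap}
For each $\mu>0$ with $\mu\notin\frac12\N_0$ there is $s_\mu$ with the following property.
If $x\in B_{d/2}(x_0)$ and the inequalities
\begin{equation}\label{eqn:trap}
N_x(s)<\mu,\qquad\|g_x(s)\|>\exp(-be^s)
\end{equation}
hold at one time $s\ge s_\mu$, then they hold at all later times.
\end{lemma}

\begin{proof}
Up to and including a first exit time we have $\eps_x\le\exp(-be^s)$. By Lemma~\ref{lem:freq},
\eqref{eqn:gap}, \eqref{eqn:osc} and $U_x\ge0$,
\begin{equation}\label{eqn:gapode}
N_x'\le-\dist(N_x,\tfrac12\N_0)^2+o(1),\qquad\frac{d}{ds}\log\|g_x\|\ge-\mu-1 .
\end{equation}
For large $s$ this gives $N_x'<0$ when $N_x=\mu$, and $\frac{d}{ds}(\log\|g_x\|+be^s)>0$.
So neither inequality in \eqref{eqn:trap} can be the first to fail.
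\end{proof}

\begin{lemma}\label{lem:uniform}
There is $m\in\N_0$ such that $N_{x_0}(s)\to m/2$. Moreover there are $r_0\in(0,d/4)$, $s_0$, $A>0$ and
$\mu_0\in(0,\frac14)$ such that, for all $x\in B_{2r_0}(x_0)$ and $s\ge s_0$,
\begin{equation}\label{eqn:uniform}
N_x(s)<\tfrac m2+\tfrac14,\qquad\|g_x(s)\|\ge e^{-As},
\end{equation}
and
\begin{equation}\label{eqn:point}
|w(x,t)|\ge\tfrac12\|g_x(s)\|\qquad\mbox{if }N_x(s)\le\mu_0 .
\end{equation}
\end{lemma}

\begin{proof}
At $x_0$ the second inequality in \eqref{eqn:trap} holds for large $s$ by Theorem~\ref{thm:lower}.
So Lemma~\ref{lem:trap} applies with every $\mu>\liminf N_{x_0}$ outside $\frac12\N_0$, and $N_{x_0}$ converges.
By \eqref{eqn:gapode} the limit is some $m/2$.
At one fixed large time, \eqref{eqn:trap} with $\mu=\frac m2+\frac14$ holds for all $x$ near $x_0$ by continuity.
Lemma~\ref{lem:trap} and \eqref{eqn:gapode} now give \eqref{eqn:uniform}.

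For large $s$ the source in \eqref{eqn:g} vanishes on $|y|\le2$, and $U_x$ is bounded.
After increasing $s_0$, interior estimates and \eqref{eqn:gapode} yield
\[
\sup_{|y|\le1}|\nabla g_x(y,s)|\le C\sup_{s-1\le\sigma\le s}\|g_x(\sigma)\|\le C\|g_x(s)\| .
\]
With $\bar g=\langle g_x,1\rangle$ we also have $\|g_x-\bar g\|^2\le2N_x\|g_x\|^2$.
Averaging over a ball of radius $\eta\le1$ gives
\[
|g_x(0,s)-\bar g|\le C\bigl(\eta+\eta^{-n/2}N_x^{1/2}\bigr)\|g_x\| .
\]
Choose $\eta$ and then $\mu_0$ so small that, for $N_x\le\mu_0$, the right side is at most $\frac14\|g_x\|$ and
$|\bar g|\ge\frac34\|g_x\|$. Since $g_x(0,s)=w(x,t)$, this proves \eqref{eqn:point}.
\end{proof}

\subsection{Passing to the final time}

On small scales $w$ looks like a caloric polynomial, as it does for bounded coefficients, \cite{HL,Chen}.
Here we have no compactness at $t=T$. Instead we use Lemma~\ref{lem:trap} to fix the sign of $w$, and reach
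the final time by the maximum principle.

\begin{lemma}\label{lem:final}
Let $M=2A+1$, $x_j\in B_{r_0}(x_0)$ and $r_j\searrow0$. After passing to a subsequence, there is a polynomial
$P\not\equiv0$ of degree at most $m$ such that, for every compact $E\subset\{P\ne0\}$ and all large $j$,
\begin{equation}\label{eqn:final}
|w(x,t)|\ge r_j^M\quad\mbox{and}\quad N_x(s)\le\tfrac14\qquad\mbox{for }x\in x_j+r_jE,\ \ 0<\tau\le r_j^3 .
\end{equation}
\end{lemma}

\begin{proof}
For $\xi\in\R^n$ and $0<\theta<T/r_j^2$ let
\[
\begin{aligned}
w_j(\xi,-\theta)&=c_j\exp\Bigl(\int_1^\theta r_j^2V(x_j,T-r_j^2\theta')\,d\theta'\Bigr)(\chi w)(x_j+r_j\xi,T-r_j^2\theta),\\
I_j(\xi,\theta)&=\Bigl(\int w_j(\xi+\sqrt\theta\,y,-\theta)^2\rho(y)\,dy\Bigr)^{1/2},
\end{aligned}
\]
with $c_j>0$ chosen so that $I_j(0,1)=1$. If $x=x_j+r_j\xi$ and $\tau=r_j^2\theta$, then
\eqref{eqn:mass}, \eqref{eqn:H1}, \eqref{eqn:osc} and \eqref{eqn:uniform} give
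\begin{equation}\label{eqn:I}
\theta\,\partial_\theta\log I_j(\xi,\theta)=N_x(s)+o(1)\qquad\mbox{as }j\to\infty,
\end{equation}
locally uniformly in $(\xi,\theta)\in\R^n\times(0,\infty)$.

In particular $I_j(0,\cdot)$ is locally bounded, so the $w_j$ are bounded in $L^2$ on each compact subset of
$\R^n\times(-\infty,0)$. On such a set, for large $j$, they solve heat equations with potentials that tend to zero
uniformly, by \eqref{eqn:H1}. A subsequence therefore converges locally uniformly to a caloric function $w_\infty$.
By \eqref{eqn:tail} and \eqref{eqn:uniform}, the region $|y|>K$ contributes at most a fraction $C/K^2$ of
$I_j(\xi,\theta)^2$. Hence $I_j$ converges locally uniformly to the corresponding quantity $I_\infty$ for $w_\infty$.
We obtain $I_\infty(0,1)=1$ and $I_\infty(0,\theta)\le\theta^{m/2+1/4}$ for $\theta\ge1$.

The Hermite coefficients of degree $k$ of $y\mapsto w_\infty(\sqrt\theta\,y,-\theta)$ are constant multiples
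of $\theta^{k/2}$. So they vanish for $k>m$, and $w_\infty(\cdot,-\theta)=e^{-\theta\Delta}P$ for a polynomial
$P\not\equiv0$ of degree at most $m$.

Let $E'\subset\{P\ne0\}$ be the closed $\delta$-neighbourhood of $E$, for some $\delta>0$.
As $\theta\to0$, $I_\infty(\xi,\theta)\to|P(\xi)|$ uniformly on $E'$. Fix $\theta>0$ so small that
\[
\log I_\infty(\xi,e\theta)-\log I_\infty(\xi,\theta)<\mu_0/2\qquad\mbox{for }\xi\in E'.
\]
By \eqref{eqn:I}, for large $j$ and each $x\in x_j+r_jE'$ we have $N_x<\mu_0$ at some
$\tau\in[\theta r_j^2,e\theta r_j^2]$. By Lemma~\ref{lem:trap} and \eqref{eqn:uniform}, $N_x<\mu_0$ for all
$\tau\le\theta r_j^2$. Now \eqref{eqn:point} gives
\[
|w(x,t)|\ge\tfrac12\tau^A\qquad\mbox{for }x\in x_j+r_jE',\ \ 0<\tau\le\theta r_j^2 .
\]
Let $x\in x_j+r_jE$. In the cylinder $B_{\delta r_j}(x)\times[T-\theta r_j^2,T)$ the function $w$ has one sign.
Since $V\ge0$, $|w|$ is a supersolution of the heat equation there. Comparison with the first Dirichlet mode
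of the ball gives
\[
|w(x,t)|\ge\tfrac12(\theta r_j^2)^Ae^{-C\theta/\delta^2}\qquad\mbox{for }0<\tau\le\theta r_j^2,
\]
and \eqref{eqn:final} follows for large $j$.
\end{proof}

\subsection{Uniqueness}

We say that a function $D\ge0$, defined near $x_0$, is of {\it polynomial type at $x_0$\/} if there are $m$, $M$, $r_0>0$
with the following property. Any sequences $x_j\in B_{r_0}(x_0)$, $r_j\searrow0$ have a subsequence, and a polynomial
$P\not\equiv0$ of degree at most $m$, such that for each compact $E\subset\{P\ne0\}$ we have $D\ge r_j^M$ on
$x_j+r_jE$ for large $j$.

\begin{lemma}\label{lem:cover}
If $D$ is of polynomial type at $x_0$, then $\sup_{B_r(x_0)}D\ge r^M$ for all small $r$, and
$Z=\{D=0\}\cap B_{r_0}(x_0)$ has Hausdorff dimension at most $n-1$.
\end{lemma}

\begin{proof}
If the first claim failed along $r_j\searrow0$, we would get a contradiction by taking $x_j=x_0$ and for $E$ one
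point of $B_1(0)$ at which $P\ne0$.

Let $\eta\in(0,1)$. If $P\not\equiv0$ has degree at most $m$, the points of $B_2(0)$ within distance $2\eta$ of
$\{P=0\}$ form a set of volume at most $C(n,m)\eta$, \cite{Wongkew}. Using a maximal $\eta$-separated set, we can
therefore cover any subset of $\{\xi\in B_1(0):\dist(\xi,\{P=0\})<\eta\}$ by at most $C_0\eta^{1-n}$ balls of radius
$\eta$ centred in that subset, where $C_0=C_0(n,m)$.
Apply the definition with $E=\{|\xi|\le1:\dist(\xi,\{P=0\})\ge\eta\}$ and argue by contradiction.
This gives $r_\eta>0$ such that, for $x\in Z$ and $r\le r_\eta$, the set $Z\cap B_r(x)$ is covered by at most
$C_0\eta^{1-n}$ balls of radius $\eta r$ centred in $Z$. Iteration gives
$\dim Z\le n-1+\log C_0/\log(1/\eta)$, and we let $\eta\to0$.
\end{proof}

\begin{theorem}\label{thm:regular}
Let $p>1$, let $u\not\equiv v$ be solutions satisfying \eqref{eqn:rate}, and let $x_0\in\Omega$ be regular for both.
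Then $|u^*-v^*|$ is of polynomial type at $x_0$. In particular $u^*-v^*$ does not vanish to infinite order at $x_0$,
and the common regular points at which $u^*=v^*$ form a set of Hausdorff dimension at most $n-1$.
\end{theorem}

\begin{proof}
Choose $B$ so small that $V$ is bounded on $B\times(0,T)$. Then \eqref{eqn:H1} holds.
By \eqref{eqn:freq} with $c=0$ and Theorem~\ref{thm:lower}, $N_{x_0}'\le Ce^{-2s}$ for large $s$, which gives
\eqref{eqn:H2}. Let $t\to T$ in \eqref{eqn:final} and apply Lemma~\ref{lem:cover}.
Countably many of the resulting balls cover the set of common regular points.
\end{proof}

\section{Problem 3}\label{sec:P3}

\begin{problem}\label{P3}
Let $(n-2)p<n+2$. Given $\arctan u^*$ near one blow-up point $x_0\in\Omega$, up to an error that vanishes to infinite
order at $x_0$, determine $u$ in $\Omega\times(0,T)$.
\end{problem}

We use the arctangent, with $\arctan(\pm\infty)=\pm\pi/2$, in order to compare infinite values.
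Where the profiles are finite, $|\arctan u^*-\arctan v^*|\le|u^*-v^*|$, so this choice only weakens the data.

Put $\beta=1/(p-1)$ and $\kappa=\beta^\beta$. In this section $p$ is subcritical and the solutions obey the type~I bound
\begin{equation}\label{eqn:typeI}
\|u(t)\|_\infty+\|v(t)\|_\infty\le C\tau^{-\beta},
\end{equation}
which implies \eqref{eqn:rate}. For subcritical $p$ this bound is automatic. It is proved in \cite{GMS1,GMS2} for
$\R^n$ and for convex domains, in \cite{Quittner} for nonnegative solutions on general domains, and in the
preprint \cite{MTZ} for solutions of either sign on general domains.

\subsection{Behaviour of a single solution}

The function $W^u_x(y,s)=\tau^\beta u(x+\sqrt\tau\,y,t)$ of \cite{GK85} is bounded and solves
\begin{equation}\label{eqn:W}
W_s=LW-\beta W+F(W).
\end{equation}
We use the Liouville theorem of Merle and Zaag \cite{MZ}: for $(n-2)p<n+2$, the only bounded solutions of
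\eqref{eqn:W} on $\R^n\times\R$ are $0$, $\pm\kappa$ and $\pm\kappa(1+e^{s-\sigma})^{-\beta}$, $\sigma\in\R$.
If $x_j$ stays in a compact subset of $\Omega$ and $s_j\to\infty$, a subsequence of $W^u_{x_j}(\cdot,s_j+\cdot)$
converges in $C^{2,1}_{\rm loc}$ to one of these. Hence, as $t\to T$,
\begin{equation}\label{eqn:MZ}
\tau^\beta|u|\le\kappa+o(1),\qquad\tau^{\beta+1/2}|\nabla u|+\tau^{\beta+1}|\Delta u|\to0,
\end{equation}
uniformly on compact subsets of $\Omega$. With the same uniformity, $a(s)=\tau^\beta u(x,t)$ satisfies
\begin{equation}\label{eqn:ode}
a'=\bigl(|a|^{p-1}-\kappa^{p-1}\bigr)a+o(1).
\end{equation}

We need a quantitative form of the nondegeneracy of blow-up, \cite{GK89}. The barrier in its proof is a
standard one, cf.\ \cite[Section~25]{QS}.

\begin{lemma}\label{lem:barrier}
Let $\delta\in(0,\kappa)$ and let $x$ range over a compact subset of $\Omega$. There is $C_\delta$ such that,
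if $\tau_1=T-t_1$ is small enough and $\tau_1^\beta|u(x,t_1)|\le\kappa-\delta$, then
$|u|\le C_\delta\tau_1^{-\beta}$ on $B_{\sqrt{\tau_1}/2}(x)\times[t_1,T)$.
\end{lemma}

\begin{proof}
By \eqref{eqn:MZ}, $\tau^\beta|u|<\kappa-\delta/2$ at time $t_1$ on the closed ball of radius $\sqrt{\tau_1}$ about $x$.
By \eqref{eqn:ode} this remains true on that ball for $t_1\le t<T$. Set
\[
z=(\kappa-\delta/4)\Theta^{-\beta},\qquad\Theta(\xi,t)=\tau+\eta\tau_1\bigl(1-|\xi-x|^2/\tau_1\bigr)^2 .
\]
In the ball, $|\Delta\Theta|+|\nabla\Theta|^2/\Theta\le C\eta$, and so
\[
z_t-\Delta z-z^p\ge\frac z\Theta\bigl(\kappa^{p-1}-(\kappa-\delta/4)^{p-1}-C\eta\bigr).
\]
For small $\eta=\eta(\delta)>0$ the right side is positive, and $z\ge|u|$ on the parabolic boundary.
The comparison principle gives $|u|\le z$.
\end{proof}

It follows that at each $x\in\Omega$ either $x$ is regular, or $W^u_x\to\kappa$, or $W^u_x\to-\kappa$, locally uniformly
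in $y$. In particular $u^*(x)\in[-\infty,\infty]$ exists at every point of $\Omega$.

At a blow-up point $W$ need not be close to its limit when $|y|$ is of order $\sqrt s$.
What we shall use is that it changes slowly there. For positive solutions of the Cauchy problem, statements of this kind go back to
\cite{FK,HV,V92}. We prove a local version that does not distinguish between the possible profiles.

\begin{lemma}\label{lem:slow}
Let $W=W^u_{x_0}\to\kappa$. Then for every $K>0$ and $\alpha\in(0,\frac12)$, as $s\to\infty$,
\begin{equation}\label{eqn:slow}
\sup_{|y|\le K\sqrt s,\ 0\le\sigma\le1}|W(y,s+\sigma)-W(y,s)|=O(s^{-1/4}),\qquad
\sup_{|y|\le s^\alpha}|W(y,s)-\kappa|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
This is given in Appendix~\ref{sec:app}.
\end{proof}

\subsection{The frequency at a blow-up point}

Suppose now that $u\not\equiv v$ and $u^*(x_0)=v^*(x_0)=+\infty$, and take $B$ and $\chi$ as in Section~\ref{sec:P2}.
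By homogeneity,
\[
U_x=\Phi(W^u_x,W^v_x),\qquad\Phi(\kappa,\kappa)=\beta+1 .
\]
On bounded sets $\Phi$ is H\"older continuous with exponent $\gamma=\min\{1,p-1\}$.
So $\tau V$ is bounded, and \eqref{eqn:H1} follows from \eqref{eqn:MZ}.

The difficulty is \eqref{eqn:H2}. On its own, \eqref{eqn:freq} gives only $N\le Cs$.
This allows $g$ to live at $|y|\sim\sqrt s$, where $U$ may oscillate by an amount of order one and the gaps in the
spectrum give no information. We therefore move the slowly varying part of $U$ into the principal operator.

\begin{lemma}\label{lem:bounded}
The frequency $N=N_{x_0}$ is bounded as $s\to\infty$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:lower} we may assume $\eps\le e^{-s}$. On the support of $g$ define
\[
\tilde U(y,s)=\int_0^1U(y,s+\sigma)\,d\sigma,\qquad
\tilde N=N-\frac{\langle\tilde Ug,g\rangle}{\|g\|^2},\qquad\tilde X=(L+\tilde U+\tilde N)g .
\]
Then $|N-\tilde N|\le C$ and $\tilde X\perp g$. As in Lemma~\ref{lem:freq},
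\[
\begin{aligned}
\|g\|^2\tilde N'&=-2\|\tilde X\|^2-2\langle\tilde X,(U-\tilde U)g+f\rangle-\langle\tilde U_sg,g\rangle\\
&\le\|(U-\tilde U)g\|^2+\|f\|^2-\langle\tilde U_sg,g\rangle .
\end{aligned}
\]
The functions $U-\tilde U$ and $\tilde U_s=U(\cdot,s+1)-U(\cdot,s)$ are bounded.
By Lemma~\ref{lem:slow}, applied to $u$ and $v$, they are $O(s^{-\gamma/4})$ on $|y|\le K\sqrt s$.
Using \eqref{eqn:tail} outside this ball, we find
\[
\tilde N'\le C_Ks^{-\gamma/4}+\frac{C_1(1+N)}{K^2s},
\]
with $C_1$ independent of $K$. Take $K^2=2C_1$ and a constant $C_2$ such that $Y=\tilde N+C_2\ge1+N$.
Then $Y'\le Cs^{-\gamma/4}+Y/(2s)$. Since $1-\gamma/4>1/2$, integration gives
\[
1+N\le Cs^{1-\gamma/4}.
\]

Now choose $\alpha$ with $1-\gamma/4<2\alpha<1$. By \eqref{eqn:tail}, the fraction of $\|g\|^2$ that comes from
$|y|>s^\alpha$ tends to zero. On $|y|\le s^\alpha$ we have $U\to\beta+1$ uniformly, by Lemma~\ref{lem:slow}. Hence
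\begin{equation}\label{eqn:const}
\|(U-\beta-1)g\|=o(1)\|g\| .
\end{equation}
By \eqref{eqn:freq} and \eqref{eqn:gap}, $N'\le-\dist(N,\frac12\N_0)^2+\frac1{32}$ from some time on.
After that time $N$ cannot cross any of the levels $\frac k2+\frac14$, $k\in\N_0$, from below.
\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{thm:main}
Let $p>1$, $(n-2)p<n+2$, and let $u\not\equiv v$ be solutions of \eqref{eqn:pde} satisfying \eqref{eqn:typeI}.
Put $D=|\arctan u^*-\arctan v^*|$.
\begin{itemize}
\item[(i)] For every $x_0\in\Omega$ there is $M$ such that $\sup_{B_r(x_0)}D\ge r^M$ for all small $r>0$.
\item[(ii)] The set $\{x\in\Omega:u^*(x)=v^*(x)\}$ has Hausdorff dimension at most $n-1$.
\item[(iii)] If $u^*(x_0)=v^*(x_0)$ is infinite, then there is an integer $m\ge2$ such that
\[
\|W^u_{x_0}(s)-W^v_{x_0}(s)\|=\exp\bigl((1-\tfrac m2+o(1))s\bigr)\qquad\mbox{as }s\to\infty .
\]
\end{itemize}
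\end{theorem}

\begin{proof}
Statement (i) is trivial if $D(x_0)>0$. By Lemma~\ref{lem:cover} and a countable covering, (i) and (ii) will follow
once we show that $D$ is of polynomial type at each $x_0$ with $u^*(x_0)=v^*(x_0)$.
If this common value is finite, then $x_0$ is regular for both solutions and $D\ge c|u^*-v^*|$ nearby, so
Theorem~\ref{thm:regular} applies. Otherwise we may change both signs, if necessary, and assume that it is $+\infty$.

By Lemma~\ref{lem:bounded}, the hypotheses of Lemmas~\ref{lem:trap}--\ref{lem:final} hold.
In particular $N_{x_0}\to m/2$, and \eqref{eqn:mass}, \eqref{eqn:const} give
$\log\|g_{x_0}\|=(\beta+1-\frac m2+o(1))s$. Since
\[
\|W^u_{x_0}-W^v_{x_0}\|=e^{-\beta s}\|g_{x_0}\|+O\bigl(\exp(-ce^s)\bigr),
\]
and the left side tends to zero, this proves (iii).

At a fixed time close to $T$, both solutions are positive near $x_0$. By \eqref{eqn:ode} we can shrink $r_0$ so that
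\begin{equation}\label{eqn:sign}
\tau^\beta u>-\kappa/2,\qquad\tau^\beta v>-\kappa/2\qquad\mbox{on }B_{2r_0}(x_0)
\end{equation}
at all later times. Fix $\delta\in(0,\kappa/2)$ with $p(\kappa-\delta)^{p-1}\ge\beta+\frac34$.

Let $x_j$, $r_j$, $P$, $E$ and $M$ be as in Lemma~\ref{lem:final}, let $j$ be large, $x\in x_j+r_jE$ and
$s_1=3\log(1/r_j)$. That lemma bounds $|u-v|$ from below at $x$. To bound $D(x)$ from below we also need to know that
one of the two solutions is not too large there.

Suppose that $\tau^\beta u(x,t)$ and $\tau^\beta v(x,t)$ both exceed $\kappa-\delta$ throughout an interval $[s_1,s]$.
Then $U_x(0,\cdot)\ge\beta+\frac34$ on this interval. By \eqref{eqn:mass}, \eqref{eqn:osc} and \eqref{eqn:final},
the logarithmic derivative of $\|g_x\|$ is at least $\beta+\frac14$ there.
With \eqref{eqn:uniform} and \eqref{eqn:typeI} we obtain
\[
-As_1+(\beta+\tfrac14)(s-s_1)\le\log\|g_x(s)\|\le\beta s+C .
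\]
For large $j$ this forces $s<A's_1$, where $A'=4(A+\beta)+2$.

So at some time in $[s_1,A's_1]$ one of $\tau^\beta u(x,t)$, $\tau^\beta v(x,t)$ is at most $\kappa-\delta$.
By \eqref{eqn:sign} its modulus is at most $\kappa-\delta$ as well. Lemma~\ref{lem:barrier} shows that, for $t$ near $T$,
\[
\min\{|u(x,t)|,|v(x,t)|\}\le R_j:=C_\delta\,r_j^{-3\beta A'} .
\]
Since $|u(x,t)-v(x,t)|\ge r_j^M$ by \eqref{eqn:final}, letting $t\to T$ gives
\[
D(x)\ge\frac{r_j^M}{1+(R_j+1)^2}\ge r_j^{M+6\beta A'+1}
\]
for large $j$. The exponent does not depend on the sequences or on $E$. Thus $D$ is of polynomial type at $x_0$.
\end{proof}

The blow-up time need not be known in advance, since the equation is autonomous.

\begin{corollary}\label{cor:main}
Let $(n-2)p<n+2$ and let $u$, $v$ be solutions with type~I blow-up at times $T_1$, $T_2$.
Suppose that their final profiles agree on a set of positive measure, or that $\arctan u^*-\arctan v^*$ vanishes to
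infinite order at one point of $\Omega$. Then $u(\cdot,T_1-\tau)=v(\cdot,T_2-\tau)$ for $0<\tau<\min\{T_1,T_2\}$.
\end{corollary}

\begin{proof}
Translate the longer-lived solution in time and apply Theorem~\ref{thm:main} with $T=\min\{T_1,T_2\}$.
\end{proof}

\begin{remark}(Symmetry and sharpness)
Let $J$ be an isometry that preserves $\Omega$ and take $v(x,t)=u(Jx,t)$. If the profile is invariant under $J$ to
infinite order at one point, then the whole solution is invariant under $J$. If $J$ is a reflection and $u$ is not
symmetric, then $u^*=v^*$ on the mirror, so the bound $n-1$ in (ii) cannot be lowered.
For $\Omega=\R^n$ and $v=\pm\kappa\tau^{-\beta}$, statement (ii) reduces to the bound on the dimension of the blow-up
set that is contained, for positive solutions, in \cite{V93}.
\end{remark}

\appendix
\section{Appendix: Problem 3}\label{sec:app}

Let $W=W^u_{x_0}\to\kappa$. With $\chi$ as in Section~\ref{sec:P2}, put
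$\psi(y,s)=\chi(x_0+e^{-s/2}y)(W(y,s)-\kappa)$. By \eqref{eqn:MZ}, $|\kappa+\psi|\le\kappa+o(1)$ uniformly on $\R^n$, and
$\|\psi\|+\|\nabla\psi\|\to0$. Moreover
\begin{equation}\label{eqn:psi}
\psi_s=(L+1)\psi+G(\psi)+h,\qquad G(\psi)=F(\kappa+\psi)-F(\kappa)-F'(\kappa)\psi .
\end{equation}
Here $h$ is $\tau^{\beta+1}$ times the residual of $\chi u+(1-\chi)\kappa\tau^{-\beta}$ in the equation
\eqref{eqn:pde}. So it is bounded and vanishes for $|y|<de^{s/2}$. Writing $\|\cdot\|_q$ for the norm of
$L^q(\rho\,dy)$, we have $\|h\|_6\le e^{-s}$ for large $s$. Since $\psi$ is bounded,
\[
|G(\psi)-c_0\psi^2|\le C|\psi|^3,\qquad c_0=\tfrac12F''(\kappa)>0 .
\]
We shall use Mehler's formula
\begin{equation}\label{eqn:Mehler}
(e^{\theta L}\phi)(y)=\int\phi\bigl(e^{-\theta/2}y+(1-e^{-\theta})^{1/2}y'\bigr)\rho(y')\,dy'
\end{equation}
and Nelson's inequality $\|e^{\theta L}\phi\|_q\le\|\phi\|$ for $e^\theta\ge q-1$, \cite{Nelson}.

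The first step is a \L ojasiewicz inequality of the kind used by Colding and Minicozzi \cite{CM} for cylinders.
The quadratic term in it is the one found in \cite{FK,HV}, and the use of smoothing after a time delay is from \cite{HV}.

\begin{lemma}\label{lem:loj}
For large $s$ we have $\int_s^\infty\|\psi_s\|^2\,d\sigma\le Cs^{-3}$ and $\|\psi(s)\|\le Cs^{-1}$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the primitive of $G$ with $\mathcal G(0)=0$, so that $|\mathcal G(\psi)|\le C|\psi|^3$, and let
\[
\mathcal E(s)=-\tfrac12\langle(L+1)\psi,\psi\rangle-\int\mathcal G(\psi)\rho\,dy+e^{-s}.
\]
Then $\mathcal E\to0$ and, for large $s$,
\begin{equation}\label{eqn:diss}
\mathcal E'=-\langle\psi_s-h,\psi_s\rangle-e^{-s}\le-\tfrac12\bigl(\|\psi_s\|^2+e^{-s}\bigr).
\end{equation}
In particular $\mathcal E>0$.

Fix a large $s$ and put $\lambda=(\mathcal E(s-3)-\mathcal E(s))^{1/2}$. By \eqref{eqn:diss}, $e^{-s}\le\lambda^2$, and there
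is $\sigma\in[s-1,s]$ with $\|\psi_s(\sigma)\|\le2\lambda$. Put $a=\|\psi(\sigma)\|+\lambda$, which tends to zero as
$s\to\infty$. Again by \eqref{eqn:diss}, $\|\psi(\sigma-2)\|\le Ca$.
Since $|\psi|$ is a subsolution of $z_s=Lz+Cz+|h|$, Nelson's inequality with $\theta=2$ gives
$\|\psi(\sigma)\|_6\le Ca$.

We now work at the time $\sigma$. Let $\Pi$ be the orthogonal projection onto
\[
\ker(L+1)=\{y\cdot Hy-2\tr H:\ H\mbox{ a symmetric matrix}\},
\]
and write $\psi_0=\Pi\psi$, $\psi_1=\psi-\psi_0$. Equation \eqref{eqn:psi} and its projection give
\[
\|\psi_1\|\le2\|(L+1)\psi\|\le C(\lambda+a^2),\qquad\|\Pi(\psi^2)\|\le C(\lambda+a^3).
\]
The range of $\Pi$ is a finite dimensional space of polynomials, and so
\[
\|\Pi(\psi^2-\psi_0^2)\|\le C\|\psi_1(\psi+\psi_0)\|_{3/2}\le C\|\psi_1\|\,\|\psi+\psi_0\|_6\le Ca(\lambda+a^2).
\]
If $\psi_0$ corresponds to the matrix $H$, then $\Pi(\psi_0^2)$ corresponds to $8H^2$. To see this, diagonalise $H$ and use
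the Hermite expansion
\[
(y_i^2-2)^2=(y_i^4-12y_i^2+12)+8(y_i^2-2)+8 .
\]
Thus $\|\psi_0\|^2\le C\|\Pi(\psi_0^2)\|\le C(\lambda+a^3)$. With the bound on $\psi_1$ and the smallness of $a$, this
gives $a^2\le C\lambda$.

Finally, substituting \eqref{eqn:psi} into the definition of $\mathcal E$, we get
\[
\mathcal E(s)\le\mathcal E(\sigma)\le C(\lambda a+a^3+\lambda^2)\le C\lambda^{3/2},
\qquad\mbox{that is,}\qquad\mathcal E(s)^{4/3}\le C\bigl(\mathcal E(s-3)-\mathcal E(s)\bigr).
\]
It follows that $\mathcal E(s)^{-1/3}-\mathcal E(s-3)^{-1/3}\ge c>0$. This is the mean value theorem if
$\mathcal E(s-3)\le2\mathcal E(s)$, and is immediate otherwise since $\mathcal E$ is bounded.
Hence $\mathcal E(s)\le Cs^{-3}$, and the first claim follows from \eqref{eqn:diss}. For the second,
\[
\|\psi(s)\|\le\sum_{k\ge0}\int_{2^ks}^{2^{k+1}s}\|\psi_s\|\,d\sigma\le C\sum_{k\ge0}(2^ks)^{1/2}(2^ks)^{-3/2}\le Cs^{-1}.\qedhere
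\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
On the sets in \eqref{eqn:slow} we have $W=\kappa+\psi$ for large $s$.
Let $z$ be either $\psi$ or $\psi(\cdot,\cdot+\sigma)-\psi$, where $0\le\sigma\le1$. In both cases
\[
z_s=Lz+qz+\tilde h,\qquad q\le p(\kappa+o(1))^{p-1}-\beta=1+o(1),
\]
where $\tilde h$ is bounded and vanishes for $|y|<de^{s/2}$, uniformly in $\sigma$.

Fix $\eta>0$ and $K>0$, and let $1\le\theta\le\log s$ and $|y|\le Ke^{\theta/2}$.
For large $s$ the comparison principle gives
\[
|z(y,s)|\le e^{(1+\eta)\theta}\Bigl((e^{\theta L}|z(s-\theta)|)(y)+\int_{s-\theta}^s(e^{(s-s')L}|\tilde h(s')|)(y)\,ds'\Bigr).
\]
In the first term, \eqref{eqn:Mehler} averages against a Gaussian whose mean has modulus at most $K$ and whose variance
is between $1-e^{-1}$ and $1$ times that of $\rho$. Its density with respect to $\rho\,dy$ is therefore bounded in
$L^2(\rho\,dy)$ by a constant $C_K$. In the second term only $|y'|\ge e^{s/3}$ contributes to \eqref{eqn:Mehler},
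so this term is at most $e^{-s}$. Hence
\[
|z(y,s)|\le e^{(1+\eta)\theta}\bigl(C_K\|z(s-\theta)\|+e^{-s}\bigr).
\]
For the time difference, Lemma~\ref{lem:loj} gives $\|z(s-\theta)\|\le Cs^{-3/2}$. The choice $\theta=\log s$,
$\eta=\frac14$ proves the first part of \eqref{eqn:slow}.
For $z=\psi$ we have $\|z(s-\theta)\|\le Cs^{-1}$. The choice $K=1$, $\theta=2\alpha\log s$, with $2\alpha(1+\eta)<1$,
proves the second.
\end{proof}

\end{document}
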